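\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\trivrep}{\mathbf{1}}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}

\title[Irreducible smooth modulo $p$ representations]{On a classification of irreducible smooth modulo $p$ representations of a $p$-adic reductive group and its covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

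\begin{document}
\begin{abstract}
We classify the irreducible smooth modulo $p$ representations of a finite central extension of a $p$-adic reductive group in terms of supercuspidal representations.
Admissibility is replaced by a weak form of Schur's lemma, which always holds over an uncountable coefficient field.
This extends theorems of Abe, Abe--Henniart--Herzig--Vign\'eras, Henniart--Vign\'eras and Kozio\l--Peskin.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field of residue characteristic $p$, $\mathbf{G}$ a connected reductive group over $F$ and $C$ a field of characteristic $p$.
This paper is about irreducible smooth representations over $C$ of $\mathbf{G}(F)$ and of its covering groups.
For $\GL_2(F)$, Barthel and Livn\'e~\cite{BL} described those having a central character, up to the supersingular ones.
For \emph{admissible} representations, their theorem was extended to $\GL_n$ by Herzig~\cite{He}, to split groups by Abe~\cite{Abe} and to all $\mathbf{G}$ by Abe, Henniart, Herzig and Vign\'eras~\cite{AHHV}.
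Henniart and Vign\'eras~\cite{HV19} removed the assumption that $C$ is algebraically closed.
Among covering groups, Kozio\l\ and Peskin~\cite{KP} treated admissible representations of the double cover of the symplectic group, and Witthaus~\cite{Wi} studied the double cover of $\GL_2(\Q_p)$.

However, an irreducible representation need not be admissible.
The first examples are due to Le~\cite{Le}, and for $p>7$ examples are now known for $\GL_n(F)$ whenever $n>1$ and $F\ne\Q_p$~\cite{GLS,Hu,LS}.
The classification of~\cite{AHHV} does not cover them.
Ghate, Le and Sheth~\cite{GLS} proved that some particular parabolic inductions of such representations are irreducible.
It is also remarked in~\cite{Q} that the methods of~\cite{AHHV} remain applicable to representations having a Hecke eigenvalue.
But an eigenvalue need not exist~\cite{LS}, and the argument which produces one for $\GL_2$ breaks down for $\GL_3$~\cite{Xu}.
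Here we prove a classification which needs neither admissibility nor Hecke eigenvalues, and which holds for every finite central extension.

We turn to the statement.
Let
\[
1\to\Gamma\to G\to\mathbf{G}(F)\to 1
\]
be a topological central extension with $\Gamma$ finite; $\Gamma=1$ is allowed.
The Sylow $p$-subgroup of $\Gamma$ acts trivially on every irreducible representation.
So we lose nothing by assuming, as we always do, that $\#\Gamma$ is prime to $p$.
All representations are smooth.
We call a representation \emph{quasi-simple} if it is irreducible and the center of its endomorphism ring is algebraic over $C$.
Irreducible admissible representations and absolutely irreducible representations are quasi-simple.
\emph{If $C$ is uncountable, every irreducible representation is quasi-simple.}
A quasi-simple representation is \emph{supercuspidal} if it is not a subquotient of the parabolic induction of a quasi-simple representation of a proper Levi subgroup.

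Let $B=ZU$ be a minimal parabolic subgroup of $G$ and $\Pi$ the set of simple roots.
Write $P_\Theta=M_\Theta N_\Theta$ for the standard parabolic subgroup attached to $\Theta\subset\Pi$.
Root subgroups lift canonically to $G$.
Let $G_\Theta$ be the group generated by the root subgroups $U_{\pm\alpha}$ for $\alpha\in\Theta$, and put $Z_\alpha=Z\cap G_{\{\alpha\}}$.
As in~\cite{Abe}, the parameters are triples.
Let $\mathcal{P}$ consist of the $\Lambda=(\Pi_1,\Pi_2,\sigma_1)$ where:
\begin{itemize}
\item $\Pi_1\subset\Pi$, and $\sigma_1$ is an isomorphism class of supercuspidal representations of $M_{\Pi_1}$.
\item $\Pi_2$ is a subset of $\Pi_{\sigma_1}=\{\alpha\in\Pi\mid \alpha\perp\Pi_1,\ \text{$Z_\alpha$ acts trivially on $\sigma_1$}\}$.
\end{itemize}
Put $P_\Lambda=M_\Lambda N_\Lambda=P_{\Pi_1\cup\Pi_{\sigma_1}}$.
Then $\sigma_1$ has a unique extension to $M_\Lambda$ which is trivial on $G_{\Pi_{\sigma_1}}$ (Lemma~\ref{lem:extension}).
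Let $\Sp_\Lambda$ be the special (generalized Steinberg) representation of $M_\Lambda$ attached to $\Pi_1\cup\Pi_2$, and set
\[
I(\Lambda)=\Ind_{P_\Lambda}^G(\sigma_1\otimes\Sp_\Lambda).
\]

\begin{thm}[Theorem~\ref{thm:main}, Corollary~\ref{cor:supercuspidal}, Proposition~\ref{prop:admissible}]\label{thm:A}
The map $\Lambda\mapsto I(\Lambda)$ is a bijection from $\mathcal{P}$ onto the set of isomorphism classes of quasi-simple representations of $G$.
In particular, if $C$ is uncountable, it classifies all irreducible smooth representations.
We have $\End_G(I(\Lambda))\simeq\End_{M_{\Pi_1}}(\sigma_1)$, and $I(\Lambda)$ is admissible if and only if $\sigma_1$ is admissible.
\end{thm}

For $\Gamma=1$, the admissible part of this theorem is the classification by supercuspidal triples in~\cite{AHHV,HV19}, which we do not use in the proof.
As far as we know, the non-admissible part is new already for $\GL_3(F)$, and the admissible part is new for general covers.
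Supercuspidality has the following description.

\begin{thm}[Corollary~\ref{cor:supercuspidal}]
Let $\pi$ be quasi-simple. Then the following are equivalent.
\begin{enumerate}
\item $\pi$ is supercuspidal.
\item The ordinary parts of $\pi$ for all proper parabolic subgroups vanish, and no root subgroup acts trivially on $\pi$.
\item $\pi$ is not a subquotient of $\Ind_P^G\sigma$ for any proper parabolic subgroup $P=MN$ and any representation $\sigma$ on which the center of $M$ acts locally finitely.
\end{enumerate}
\end{thm}

We also decompose the parabolic induction of any quasi-simple representation.

\begin{thm}[Corollary~\ref{cor:length}]
Let $P=MN$ be a standard parabolic subgroup and $\sigma$ the quasi-simple representation of $M$ with parameter $(\Pi_1,\Pi_2,\sigma_1)$.
Then $\Ind_P^G\sigma$ is multiplicity free of length $2^{\#(\Pi_{\sigma_1}\setminus\Pi_M)}$.
\end{thm}

The last result relates our parameters to supersingularity.
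It answers Question~9 of~\cite{Q}.
Unlike the previous theorems, it depends on the main results of~\cite{AHHV}.

\begin{thm}[Theorem~\ref{thm:Hecke}]
Assume that $\Gamma=1$ and that $C$ is algebraically closed.
If an irreducible smooth representation has one supersingular Hecke eigenvalue, then all its Hecke eigenvalues are supersingular.
A quasi-simple representation having a Hecke eigenvalue is supercuspidal if and only if this eigenvalue is supersingular.
\end{thm}

Over a countable field there are irreducible representations which are not quasi-simple~\cite{LS}.
Each of them is still of the form $I(\Lambda)$, for a unique parameter $\Lambda$ defined over the center of its endomorphism ring (Corollary~\ref{cor:all}).
We do not determine which parameters over a transcendental extension of $C$ arise in this way.
Nor do we prove that a supercuspidal representation has a Hecke eigenvalue.

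The proofs in~\cite{He,Abe,AHHV,KP} rest on the Satake transform and on a change of weight theorem.
We use instead the restriction to $B$.
There are two steps.
\begin{enumerate}
\item A subquotient of a parabolic induction has a filtration by $B$-representations attached to Bruhat cells.
The piece attached to a highest cell is stable under a parabolic subgroup $Q\supset B$ determined by the cell.
\item This symmetry alone forces the ordinary part for $Q$ to be nonzero, both for the subquotient and for the inducing data (Theorem~\ref{thm:key}).
\end{enumerate}
The second step is the main new point.
Several tools are borrowed.
Ordinary parts and their adjunction with parabolic induction are due to Emerton~\cite{Em}; see~\cite{HMS} for recent work on general smooth representations.
Vign\'eras~\cite{Vi} studied the restriction of principal series to $B$ through the Bruhat filtration, and Hauseux~\cite{Ha} computed ordinary parts along such filtrations.
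The definition of $I(\Lambda)$ is that of~\cite{Abe,AHHV}.
For admissible representations of $\mathbf{G}(F)$, supercuspidality was characterized by the adjoints of parabolic induction in~\cite{AHV}.

The paper is organized as follows.
Section~\ref{sec:prelim} contains notation and some group theory.
In Section~\ref{sec:ord} we study ordinary parts and the Bruhat filtration.
The two steps above are carried out in Section~\ref{sec:key}.
The classification and its corollaries are proved in Section~\ref{sec:class}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We keep $F,C,\mathbf{G},\Gamma,G$ as above and fix a uniformizer $\varpi$ of $F$.
For the structure theory we refer to~\cite[\S21]{Bo}.
Parabolic and Levi subgroups of $G$ are the inverse images of those of $\mathbf{G}(F)$.
A unipotent radical in $\mathbf{G}(F)$ is an increasing union of pro-$p$ groups.
By the Schur--Zassenhaus theorem, it and its closed subgroups have unique continuous liftings to $G$.
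By uniqueness, these liftings are compatible with inclusions and with conjugation.
We regard such groups as subgroups of $G$.

Fix a maximal split torus of $\mathbf{G}$.
Let $X_*$ be its group of cocharacters, $Z\subset G$ the inverse image of its centralizer and $B=ZU$ a minimal parabolic subgroup.
Let $\Delta\supset\Delta^+\supset\Pi$ be the sets of reduced, positive and simple relative roots.
Let $U_\alpha$ be the root subgroup of $\alpha\in\Delta$; it contains the one of $2\alpha$ if $2\alpha$ is a root.
The Weyl group is $W$, its Bruhat order is $\le$, and $\dot w\in G$ is a representative of $w\in W$.
For a standard Levi subgroup $M=M_\Theta$ we write $\Pi_M=\Theta$, and $W_M=W_\Theta$ is its Weyl group.
Such an $M$ is a group of the same kind as $G$, so our results apply to it.

For $\lambda\in X_*$, let $P_\lambda=M_\lambda N_\lambda$ be the parabolic subgroup in which $M_\lambda\supset Z$ has the roots $\langle\alpha,\lambda\rangle=0$ and $N_\lambda$ has the roots $\langle\alpha,\lambda\rangle>0$.
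An intersection of $U$, or of some $N_\mu$, with groups of the form $N_\lambda$ and $M_\lambda$ is the product of the root subgroups which it contains.
The product may be taken in any order, and the product map is a homeomorphism.

Put $t_\lambda=s^{2\#\Gamma}$, where $s\in G$ is any lift of $\lambda(\varpi)$.
This does not depend on $s$.
The commutator of $s$ with an element of $M_\lambda$ lies in $\Gamma$.
It follows that $t_\lambda$ is central in $M_\lambda$ and that
\[
t_{\lambda+\mu}=t_\lambda t_\mu,\qquad \dot wt_\lambda\dot w^{-1}=t_{w\lambda}.
\]
As $n\to\infty$, $t_\lambda^nut_\lambda^{-n}$ tends to $1$ uniformly for $u$ in a compact subset of $N_\lambda$.

For a parabolic subgroup $P=MN$ and a representation $\sigma$ of $M$, the space $\Ind_P^G\sigma$ consists of the locally constant $f\colon G\to\sigma$ with $f(gh)=h^{-1}f(g)$ for $h\in P$.
The group $G$ acts by left translation.
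We use the same convention for the compact induction $\cInd$ and for the space $C_c^\infty(V,\sigma)$ of locally constant compactly supported functions on a group $V$.
For a compact open $\Omega\subset V$, we write $[\Omega,v]$ for the function equal to $v$ on $\Omega$ and to $0$ elsewhere.
The special representation attached to $P$ is $\Ind_P^G\trivrep/\sum_{P'\supsetneq P}\Ind_{P'}^G\trivrep$.

A vector is \emph{$t$-finite} if it lies in a finite-dimensional $t$-stable subspace.
We say that $t$ is \emph{locally finite} on a space if all vectors are $t$-finite.
If moreover $t$ is invertible, every $t$-stable subspace is $t^{-1}$-stable.
The center of a group acts on a quasi-simple representation through operators which are algebraic over $C$.

The endomorphism ring of an irreducible $\pi$ is a division algebra.
It embeds into $\pi$ by evaluation at a nonzero vector, so its dimension is countable, and finite if $\pi$ is admissible.
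If $C$ is uncountable, it cannot contain $C(x)$.
Hence $\pi$ is quasi-simple in both cases.

\subsection{Extension to a larger Levi subgroup}
For $\Gamma=1$, the next two lemmas are essentially in~\cite[Chapter~II]{AHHV}.
We give proofs which are valid for covers.

Write $G_\alpha=G_{\{\alpha\}}$ for $\alpha\in\Pi$, and choose a representative $n_\alpha\in G_\alpha$ of the reflection $s_\alpha$.
For $\Sigma\subset\Pi$, the group $G_\Sigma$ contains all root subgroups of $M_\Sigma$ and is normalized by $Z$.
We have $M_\Sigma=ZG_\Sigma$.
Taking the commutator of $t_\lambda$ with a representative of $w$ in $G_\Sigma$, we get
\begin{equation}\label{eq:commutator}
t_{\lambda-w\lambda}\in G_\Sigma\qquad(\lambda\in X_*,\ w\in W_\Sigma).
\end{equation}

\begin{lem}\label{lem:extension}
Let $\Theta,\Sigma\subset\Pi$ be orthogonal to each other and $M=M_{\Theta\cup\Sigma}$.
Restriction to $M_\Theta$ is an isomorphism from the category of representations of $M$ trivial on $G_\Sigma$ to the category of representations of $M_\Theta$ trivial on $Z_\alpha$ for all $\alpha\in\Sigma$.
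Admissible representations correspond to each other.
\end{lem}
\begin{proof}
The groups $G_\Theta$ and $G_\Sigma$ commute.
Hence $G_\Sigma$ is normal in $M$ and $M=M_\Theta G_\Sigma$.
Since $M_\Theta\cap M_\Sigma=Z$, we have $M_\Theta\cap G_\Sigma=Z\cap G_\Sigma$.
The group $G_\Sigma$ contains $M\cap N_\Theta$ and its opposite.
So $JG_\Sigma$ is open in $M$ for every open subgroup $J\subset M_\Theta$.
It remains to show that $Z\cap G_\Sigma$ is equal to the group $Z'$ generated by the $Z_\alpha$, $\alpha\in\Sigma$.

Let $\mathcal{N}$ be generated by $Z'$ and the $n_\alpha$, $\alpha\in\Sigma$.
Since $[n_\alpha,Z]\subset Z_\alpha$, the group $Z'$ is normal in $\mathcal{N}$.
We have $n_\alpha^2\in Z'$.
A braid relation has the form $s_\alpha x=xs_\gamma$, where $x=s_\beta s_\alpha\cdots$ and $\gamma\in\{\alpha,\beta\}$.
Put $\dot x=n_\beta n_\alpha\cdots$.
As $x\gamma=\pm\alpha$, we have $n_\alpha^{-1}\dot xn_\gamma\dot x^{-1}\in G_\alpha\cap Z\subset Z'$.
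Thus the $n_\alpha$ satisfy the Coxeter relations modulo $Z'$.
Therefore $\mathcal{N}/Z'\simeq W_\Sigma$ and $\mathcal{N}\cap Z=Z'$.

Put $U'=U\cap M_\Sigma$.
We show that $U'\mathcal{N}U'$ is stable under left multiplication by $n_\alpha$ for $\alpha\in\Sigma$.
Let $n\in\mathcal{N}$.
Then $n_\alpha U'n\subset U'n_\alpha U_\alpha n$.
If $n^{-1}\alpha>0$, this is contained in $U'n_\alpha nU'$.
Otherwise $n=n_\alpha n'$ with $n'^{-1}\alpha>0$.
The Bruhat decomposition gives $G_\alpha=U_\alpha Z_\alpha\cup U_\alpha Z_\alpha n_\alpha U_\alpha$, so
\[
n_\alpha U_\alpha n\subset G_\alpha n'\subset U_\alpha\mathcal{N}U_\alpha n'\subset U'\mathcal{N}U'.
\]
The set $U'\mathcal{N}U'$ is also stable under $U'$ and $Z'$, hence it contains $G_\Sigma$.
By the Bruhat decomposition, its intersection with $Z$ is $\mathcal{N}\cap Z=Z'$.
\end{proof}

For a representation $\rho$ of a standard Levi subgroup $M$, put
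\[
\Sigma(\rho)=\{\alpha\in\Pi_M\mid\text{$U_\alpha$ acts trivially on $\rho$}\}.
\]
Every root subgroup of $M$ is conjugate to a simple one.
So $\Sigma(\rho)=\emptyset$ means that no root subgroup of $M$ acts trivially.

\begin{lem}\label{lem:trivial roots}
The group $G_{\Sigma(\rho)}$ acts trivially on $\rho$, and $\Sigma(\rho)$ is orthogonal to $\Pi_M\setminus\Sigma(\rho)$.
\end{lem}
\begin{proof}
The first claim holds because $U_{-\alpha}$ is conjugate to $U_\alpha$.
Let $\alpha\in\Sigma(\rho)$, and let $\beta\in\Pi_M$ be not orthogonal to $\alpha$.
Choose $\lambda$ with $\langle\beta,\lambda-s_\alpha\lambda\rangle>0$.
By~\eqref{eq:commutator}, $t=t_{\lambda-s_\alpha\lambda}$ acts trivially.
For $u\in U_\beta$, $v\in\rho$ and large $n$, we get $uv=t^nut^{-n}v=v$.
Hence $\beta\in\Sigma(\rho)$.
\end{proof}

We need one more elementary fact.

\begin{lem}\label{lem:chamber}
If $\mu\in W\lambda$ and $N_\mu\cap N_{-\lambda}=1$, then $\mu=\lambda$.
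\end{lem}
\begin{proof}
No root takes values of strictly opposite signs on $\lambda$ and $\mu$.
Hence a closed Weyl chamber containing $\lambda+\mu$ contains both $\lambda$ and $\mu$.
Such a chamber meets each $W$-orbit in one point.
\end{proof}

\section{Ordinary parts}\label{sec:ord}
\subsection{Definition and first properties}
Let $\mu\in X_*$ and $t=t_\mu$.
Let $V$ be a closed subgroup of $N_\mu$ normalized by $t$.
There is a compact open subgroup $V_0\subset V$ with $tV_0t^{-1}\subset V_0$: take $\bigcap_{n\ge0}t^{-n}Jt^n$ for any compact open subgroup $J\subset V$.
The groups $V_n=t^nV_0t^{-n}$ $(n\in\Z)$ are pro-$p$.
They exhaust $V$ and form a basis of neighborhoods of $1$.

Let $\pi$ be a representation of a closed subgroup $H\subset G$ containing $V$ and $t$.
For $\phi\in\Hom_V(C_c^\infty(V,C),\pi)$, we write $\phi(\Omega)=\phi([\Omega,1])$.
The normalizer of $V$ in $H$ acts on such maps by $(g\phi)(\Omega)=g\,\phi(g^{-1}\Omega g)$.

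\begin{defn}
Let $\Ord_{V,\mu}(\pi)$ be the space of $t_\mu$-finite vectors in $\Hom_V(C_c^\infty(V,C),\pi)$.
We write $\Ord_\mu$ for $\Ord_{N_\mu,\mu}$.
\end{defn}

The functor $\Ord_\mu$ is a form of Emerton's functor of ordinary parts for $P_\mu$~\cite{Em}.
It will be essential to allow smaller groups $V$.
The functor $\Ord_{V,\mu}$ is left exact.
If $\dot w\in H$, then $\dot w$ induces an isomorphism
\begin{equation}\label{eq:conjugation}
\Ord_{V,\mu}(\pi)\simeq\Ord_{\dot wV\dot w^{-1},w\mu}(\pi).
\end{equation}
For $u\in V$ and $n\in\Z$, we have
\begin{equation}\label{eq:scaling}
\phi(uV_n)=ut^n\bigl((t^{-n}\phi)(V_0)\bigr).
\end{equation}

\begin{lem}\label{lem:smooth}
\begin{enumerate}
\item A $t$-stable subspace of $\Ord_{V,\mu}(\pi)$ whose elements vanish on $V_0$ is zero.
\item If $\pi$ is a representation of $P_\mu$, then $\Ord_\mu(\pi)$ is a smooth representation of $M_\mu$.
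\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from~\eqref{eq:scaling}.
For (2), let $E\subset\Ord_\mu(\pi)$ be finite-dimensional and $t$-stable.
The $m\in M_\mu$ which normalize $V_0$ and fix $\phi(V_0)$ for all $\phi\in E$ form an open subgroup.
For such $m$, we have $(m-1)E=0$ by (1).
\end{proof}

The following lemma expresses the absence of a Haar measure in characteristic~$p$.

\begin{lem}\label{lem:no measure}
A linear map $m$ from $C_c^\infty(V,C)$ to a vector space is zero if it is invariant under left translation by a non-discrete closed subgroup $J\subset V$.
\end{lem}
\begin{proof}
Let $u\in V$ and $n\in\Z$.
The group $J'=u^{-1}Ju\cap V_n$ is nontrivial.
Choose an open normal subgroup $V'\subset V_n$ not containing $J'$.
Every orbit of $uJ'u^{-1}$ on $uV_n/V'$ has cardinality $[J':J'\cap V']$, which is divisible by $p$.
Hence $m(uV_n)=0$.
\end{proof}

\begin{defn}\label{defn:cuspidal}
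A representation $\rho$ of a standard Levi subgroup $M$ is \emph{right cuspidal} if $\Ord_{M\cap N_\mu,\mu}(\rho)=0$ for all $\mu\in X_*$ such that $M\cap N_\mu\ne1$.
It is \emph{cuspidal} if in addition $\Sigma(\rho)=\emptyset$.
\end{defn}

The first term is taken from~\cite{AHV}.

\begin{lem}\label{lem:cuspidal extension}
In the setting of Lemma~\ref{lem:extension}, a representation $\rho$ of $M$ trivial on $G_\Sigma$ is right cuspidal if and only if $\rho|_{M_\Theta}$ is right cuspidal.
\end{lem}
\begin{proof}
We have $M\cap N_\mu=(M_\Theta\cap N_\mu)\times(M_\Sigma\cap N_\mu)$.
The second factor acts trivially on $\rho$.
If this factor is nontrivial, then $\Ord_{M\cap N_\mu,\mu}(\rho)=0$ by Lemma~\ref{lem:no measure}.
This gives the ``if'' part.

Conversely, assume that $V=M_\Theta\cap N_\mu\ne1$ and $\Ord_{V,\mu}(\rho)\ne0$.
Put $\mu'=\sum_{w\in W_\Sigma}w\mu$.
Then $M\cap N_{\mu'}=V$, and $t_{\mu'}\in t_\mu^{\#W_\Sigma}G_\Sigma$ by~\eqref{eq:commutator}.
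The group $G_\Sigma$ centralizes $V$ and acts trivially on $\rho$.
Hence $\Ord_{V,\mu'}(\rho)\ne0$.
\end{proof}

\subsection{Representations attached to a cell}
For $\lambda\in X_*$, put $U^\lambda=U\cap N_\lambda$ and
\[
B_\lambda=B\cap P_{-\lambda}=(B\cap M_\lambda)\ltimes(U\cap N_{-\lambda}).
\]
We identify $B/B_\lambda$ with $U^\lambda$, and write $o$ for its base point.
The group $Z$ acts on it by conjugation.
Let $\tau$ be a representation of $B\cap M_\lambda$ \emph{on which $t_\lambda$ is locally finite}.
We inflate it to $B_\lambda$ and put
\[
X_\lambda(\tau)=\cInd_{B_\lambda}^B\tau\simeq C_c^\infty(U^\lambda,\tau).
\]
The condition on $t_\lambda$ is always understood when we use this notation.
The functor $X_\lambda$ is exact.
For $z\in Z$, we have $z[\Omega,v]=[z\Omega z^{-1},zv]$.
Hence there is an injection
\begin{equation}\label{eq:iota}
\iota\colon\tau\to\Ord_{U^\lambda,\lambda}(X_\lambda(\tau)),\qquad \iota(v)(\Omega)=[\Omega,v].
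\end{equation}
The next lemma extends the irreducibility of the Bruhat pieces of a principal series~\cite{Vi}.

\begin{lem}\label{lem:subrep}
Every $B$-subrepresentation $Y\subset X_\lambda(\tau)$ is equal to $X_\lambda(\tau')$ for a subrepresentation $\tau'\subset\tau$.
\end{lem}
\begin{proof}
Put $V=U^\lambda$ and $t=t_\lambda$.
Let $\tau'$ be the set of $v$ such that $[\Omega,v]\in Y$ for all $\Omega$.
It is a $t$-stable subspace.
Assume that the image $\overline{Y}$ of $Y$ in $C_c^\infty(V,\tau/\tau')$ is nonzero.
We may choose $V_0$ so large that $\overline{Y}\cap C^\infty(V_0,\tau/\tau')\ne0$.
Since $V_0$ is pro-$p$, this space has a nonzero $V_0$-invariant vector.
So $E=\{v\in\tau/\tau'\mid[V_0,v]\in\overline{Y}\}$ is nonzero.
The identity
\[
\sum_{u\in V_0/V_1}ut[V_0,v]=[V_0,tv]
\]
shows that $E$ is stable under $t$, hence under $t^{-1}$.
Therefore $[uV_n,v]=ut^n[V_0,t^{-n}v]$ lies in $\overline{Y}$ for all $v\in E$, $u\in V$ and $n\in\Z$.
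This contradicts the definition of $\tau'$.
Thus $Y=C_c^\infty(V,\tau')$.
Finally $\tau'=\{f(1)\mid f\in Y\}$ is stable under $B_\lambda$.
\end{proof}

The next two lemmas compare the ordinary parts of $X_\lambda(\tau)$ with those of $\tau$.
In both, $R$ is the unipotent radical of a standard parabolic subgroup.

\begin{lem}\label{lem:down}
Let $\mu\in X_*$ and $V=R\cap N_\mu$.
Assume that $\Ord_{V,\mu}(X_\lambda(\tau))\ne0$.
\begin{enumerate}
\item We have $V\cap N_{-\lambda}=1$.
\item We have $\Ord_{V\cap M_\lambda,\mu}(\tau)\ne0$.
\item If $\mu=\lambda$ and $V=U^\lambda$, then the map~\eqref{eq:iota} is bijective.
\end{enumerate}
\end{lem}
\begin{proof}
Put $t=t_\mu$.
Let $E\ne0$ be a finite-dimensional $t$-stable subspace of $\Ord_{V,\mu}(X_\lambda(\tau))$.
Let $S\subset B/B_\lambda$ be the union of the supports of the functions $\phi(V_0)$, $\phi\in E$.
It is compact and $V_0$-stable, and it is nonempty by Lemma~\ref{lem:smooth}.
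By~\eqref{eq:scaling},
\begin{equation}\label{eq:support}
\supp\phi(uV_n)\subset ut^nS\qquad(\phi\in E,\ u\in V,\ n\in\Z).
\end{equation}

First we show that $S$ meets $U^\lambda\cap M_\mu$.
Since $\phi(V_0)=\sum_{u\in V_0/V_1}\phi(uV_1)$, we have $S\subset V_0tS$.
So we can choose $x_n\in S$ and $u_n\in V_0$ with $x_n=u_ntx_{n+1}$ for $n\ge0$.
Then $x_0=g_nt^nx_n$, where $g_n=u_0(tu_1t^{-1})\cdots(t^{n-1}u_{n-1}t^{1-n})$.
The $g_n$ converge to an element $g$ with $g\in g_nV_n$ for all $n$.
Hence $x=g^{-1}x_0$ lies in $V_nt^nS=t^nS$ for all $n\ge0$.
Regard $x$ as an element of $U^\lambda$ and write $x=x_+zx_-$, with $x_\pm\in U^\lambda\cap N_{\pm\mu}$ and $z\in U^\lambda\cap M_\mu$.
The sequence $t^{-n}xt^n$ stays in the compact set $S$, and $t^{-n}x_-t^n\to1$.
So $t^{-n}x_+t^n$ is bounded, which forces $x_+=1$.
Therefore $z=\lim t^{-n}xt^n\in S$.

For $\phi\in\Ord_{V,\mu}(X_\lambda(\tau))$, define $m_\phi\colon C_c^\infty(V,C)\to\tau$ by $m_\phi(\Omega)=\phi(\Omega)(1)$.
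The map $\phi\mapsto m_\phi$ commutes with $t$, and
\begin{equation}\label{eq:equivariance}
m_\phi(b\Omega)=b\,m_\phi(\Omega)\qquad(b\in V\cap B_\lambda).
\end{equation}
We have found $\phi\in E$ with $\phi(V_0)(z)\ne0$.
The element $z$ normalizes $V$ and commutes with $t$.
So $z^{-1}\phi\in\Ord_{V,\mu}(X_\lambda(\tau))$, and $m_{z^{-1}\phi}(z^{-1}V_0z)=\phi(V_0)(z)\ne0$.
By~\eqref{eq:equivariance}, $m_{z^{-1}\phi}$ is invariant under $V\cap N_{-\lambda}$.
This group is a product of root subgroups, so Lemma~\ref{lem:no measure} gives (1).

By (1), we have $V=(V\cap N_\lambda)V'$ with $V'=V\cap M_\lambda$, and $V'$ is the stabilizer of $o$ in $V$.
We claim that every $m_\phi$ factors through the restriction map $C_c^\infty(V,C)\to C_c^\infty(V',C)$.
Choose $E$ containing $\phi$, and let $\Omega\subset V\setminus V'$ be compact and open.
Then $\Omega^{-1}o$ is a compact subset of $U^\lambda\cap N_\mu$ which does not contain $o$.
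The sets $t^n(S\cap N_\mu)t^{-n}$ shrink to $o$.
So for large $n$, the set $\Omega^{-1}o$ is disjoint from $t^nS$, and $\Omega$ is a union of cosets $uV_n$.
By~\eqref{eq:support}, $m_\phi$ vanishes on each of these cosets.
This proves the claim.
By~\eqref{eq:equivariance}, $\phi\mapsto m_\phi$ is now a nonzero map to $\Ord_{V',\mu}(\tau)$.
This is (2).

In the case of (3), we have $z=1$ for every $E$.
So the $t$-stable kernel of $\phi\mapsto m_\phi$ is zero.
Moreover $V'=1$, $\Ord_{V',\mu}(\tau)=\tau$ and $m_{\iota(v)}=v$.
Hence $\iota$ is bijective.
\end{proof}

\begin{lem}\label{lem:up}
Assume that $U^\lambda\subset R\subset P_\lambda\cap P_\mu$.
Put $V'=R\cap N_\mu\cap M_\lambda$ and $V=R\cap N_{\lambda+\mu}$.
If $\Ord_{V',\mu}(\tau)\ne0$, then $\Ord_{V,\lambda+\mu}(X_\lambda(\tau))\ne0$.
\end{lem}
\begin{proof}
Both $\lambda$ and $\mu$ are nonnegative on the roots of $R$.
Hence $V=U^\lambda\rtimes V'$, and $X_\lambda(\tau)|_V=\cInd_{V'}^V\tau$.
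Compact induction from $V'$ to $V$ gives a $Z$-equivariant injection
\[
\Hom_{V'}(C_c^\infty(V',C),\tau)\hookrightarrow\Hom_V(C_c^\infty(V,C),X_\lambda(\tau)).
\]
Explicitly, it sends $m$ to the map $\phi$ with $\phi(h)(u)=m(u'\mapsto h(uu'))$ for $u\in V$.
So it is enough to show that $t_{\lambda+\mu}$ is locally finite on $\Ord_{V',\mu}(\tau)$.
Let $E$ be a finite-dimensional $t_\mu$-stable subspace.
Choose a nonzero polynomial $q$ such that $q(t_\lambda)$ kills the vectors $m(V'_0)\in\tau$, $m\in E$.
Since $t_\lambda$ centralizes $V'$ and $t_\mu$, Lemma~\ref{lem:smooth} gives $q(t_\lambda)E=0$.
Therefore $C[t_\lambda]E$ is finite-dimensional, and it is stable under $t_\lambda t_\mu$.
\end{proof}

\begin{cor}\label{cor:disjoint}
If $\mu\in W\lambda$ and $\mu\ne\lambda$, then $X_\lambda(\tau)$ and $X_\mu(\tau')$ have no common nonzero subquotient.
\end{cor}
\begin{proof}
Otherwise, by Lemma~\ref{lem:subrep}, we may assume $X_\lambda(\tau)\simeq X_\mu(\tau')\ne0$.
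By~\eqref{eq:iota} and Lemma~\ref{lem:down}~(1) with $R=U$, we get $U\cap N_\mu\cap N_{-\lambda}=1$.
By symmetry, $U\cap N_\lambda\cap N_{-\mu}=1$.
So $N_\mu\cap N_{-\lambda}$ has neither a positive nor a negative root.
This contradicts Lemma~\ref{lem:chamber}.
\end{proof}

\subsection{The Bruhat filtration}\label{subsec:Bruhat}
Let $P=MN$ be a standard parabolic subgroup.
Fix an anti-dominant $\lambda_0$ with $P=P_{-\lambda_0}$.
Let $\sigma$ be a representation of $M$ on which $t_{\lambda_0}$ is locally finite, and put $I=\Ind_P^G\sigma$.
For an open right $P$-stable $\Omega\subset G$, let $I(\Omega)$ be the space of functions in $I$ supported in $\Omega$.
If $\Omega\ne\emptyset$, its translates cover the compact space $G/P$, so $I(\Omega)$ generates $I$.

Put $W(M)=\{w\in W\mid w\Pi_M\subset\Delta^+\}$.
The map $w\mapsto w\lambda_0$ is a bijection $W(M)\to W\lambda_0$.
The set $W(M)$ has a largest element $w_1$, and $w_1\lambda_0$ is dominant.
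For $w\in W$, put $\Omega_w=\bigcup_{v\in W,\,v\ge w}B\dot vB$.
This is open in $G$.
By the lifting property of the Bruhat order~\cite[Proposition~2.2.7]{BB}, $s_\alpha w>w$ and $v\ge w$ imply $s_\alpha v\ge w$.
The same holds on the right.
Hence, for $\alpha\in\Pi$,
\begin{equation}\label{eq:stable}
P_{\{\alpha\}}\Omega_w=\Omega_w\ \text{ if $w^{-1}\alpha>0$},\qquad \Omega_wP_{\{\alpha\}}=\Omega_w\ \text{ if $w\alpha>0$}.
\end{equation}
So for $w\in W(M)$, the set $\Omega_w$ is the union of the cells $B\dot vP$ with $v\in W(M)$, $v\ge w$.

Choose a total order $\preceq$ on $W(M)$ refining $\le$.
The sets $\Omega_{\succeq w}=\bigcup_{v\succeq w}B\dot vP$ and $\Omega_{\succ w}=\bigcup_{v\succ w}B\dot vP$ are open.
For a given $w$, we can choose the order so that $\Omega_{\succeq w}=\Omega_w$.
Let ${}^w\sigma$ be the representation $g\mapsto\sigma(\dot w^{-1}g\dot w)$ of $\dot wP\dot w^{-1}=P_{-w\lambda_0}$.
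The cell $B\dot wP/P\simeq B/B_{w\lambda_0}$ is closed in $\Omega_{\succeq w}/P$.
Hence $r_w(f)(b)=f(b\dot w)$ defines an exact sequence of $B$-representations
\begin{equation}\label{eq:Bruhat}
0\to I(\Omega_{\succ w})\to I(\Omega_{\succeq w})\xrightarrow{r_w}X_{w\lambda_0}({}^w\sigma)\to0.
\end{equation}

Let $\pi=A/A'$ be a subquotient of the $G$-representation $I$.
Let $\pi(\Omega)$ be the image of $A\cap I(\Omega)$ in $\pi$, and put
\[
\gr_w\pi=\pi(\Omega_{\succeq w})/\pi(\Omega_{\succ w})\simeq r_w(A\cap I(\Omega_{\succeq w}))/r_w(A'\cap I(\Omega_{\succeq w})).
\]
By Lemma~\ref{lem:subrep}, $\gr_w\pi\simeq X_{w\lambda_0}(\tau)$ for a $(B\cap M_{w\lambda_0})$-subquotient $\tau$ of ${}^w\sigma$.
Put
\[
W(\pi)=\{w\in W(M)\mid\gr_w\pi\ne0\}.
\]
By Corollary~\ref{cor:disjoint} and the Schreier refinement theorem, \emph{$W(\pi)$ does not depend on the order $\preceq$}.

\subsection{Quotients of a parabolic induction}
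We keep the notation of~\ref{subsec:Bruhat}.
Put $\overline{N}=N_{\lambda_0}$ and $I^\circ=I(\overline{N}P)\simeq C_c^\infty(\overline{N},\sigma)$.
We have $\dot w_1I^\circ=I(\Omega_{w_1})$.
The next lemma is one half of Emerton's adjunction~\cite{Em}.
We prove it in our setting.

\begin{lem}\label{lem:adjunction}
Let $\pi$ be a representation of $G$ and $\sigma$ a subrepresentation of $\Ord_{\lambda_0}(\pi)$.
Then the map $\psi\colon I^\circ\to\pi$, $[\Omega,v]\mapsto v(\Omega)$, extends to a $G$-homomorphism $I\to\pi$.
\end{lem}
\begin{proof}
The map $\psi$ is $M\overline{N}$-equivariant.
We first prove
\begin{equation}\label{eq:local}
\psi(gf)=g\psi(f)\quad\text{if $g\in G$ and $f,gf\in I^\circ$}.
\end{equation}
We may assume that $f=[\Omega,v]$ and $g\Omega\subset\overline{N}P$.
For $u\in\Omega$, write $gu=a(u)n(u)$ with $a(u)\in M\overline{N}$ and $n(u)\in N$.
The elements $n(u)$ lie in a compact set.
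Put $t=t_{\lambda_0}$ and $f_k=[\overline{N}_0,t^{-k}v]$.
The $f_k$ span a finite-dimensional space.
So there is an open subgroup $J\subset G$ fixing all $f_k$ and all $\psi(f_k)$.
For large $k$, the set $\Omega$ is a union of cosets $u\overline{N}_k$, and $t^{-k}n(u)t^k\in J$ for all $u\in\Omega$.
Then $f$ is a sum of functions $[u\overline{N}_k,v]=ut^kf_k$, and $gut^k\in a(u)t^kJ$.
Hence
\[
\psi(gut^kf_k)=a(u)t^k\psi(f_k)=gut^k\psi(f_k)=g\psi(ut^kf_k).
\]
This proves~\eqref{eq:local}.

Since $I^\circ$ generates $I$, it remains to show that $\sum_ig_if_i=0$ with $f_i\in I^\circ$ implies $\sum_ig_i\psi(f_i)=0$.
Take a finite partition of $G/P$ into compact open sets, each of which is contained in or disjoint from each $\supp(g_if_i)$.
Cutting the functions $g_if_i$ along it, we reduce to the case where they all have the same support.
Then $g_1^{-1}g_if_i\in I^\circ$, and~\eqref{eq:local} gives $\sum_ig_i\psi(f_i)=g_1\psi(\sum_ig_1^{-1}g_if_i)=0$.
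\end{proof}

\begin{lem}\label{lem:Ord of quotient}
Let $\pi\ne0$ be a quotient of $I$.
The $M$-homomorphism $\sigma\to\Ord_{\lambda_0}(\pi)$ which sends $v$ to $\Omega\mapsto(\text{the image of }[\Omega,v])$ is nonzero and surjective.
\end{lem}
\begin{proof}
It is nonzero because $I^\circ$ generates $I$.
Put $\mu=w_1\lambda_0$.
After translation by $\dot w_1$, the map becomes
\[
{}^{w_1}\sigma\twoheadrightarrow\tau\xrightarrow{\iota}\Ord_\mu(X_\mu(\tau))\hookrightarrow\Ord_\mu(\pi),
\]
where $X_\mu(\tau)=\gr_{w_1}\pi\subset\pi$.
The map $\iota$ is bijective by Lemma~\ref{lem:down}~(3) with $R=U$.
For $w\ne w_1$, we have $\Ord_\mu(\gr_w\pi)=0$ by Lemma~\ref{lem:down}~(1) and Lemma~\ref{lem:chamber}.
Since $\Ord_\mu$ is left exact, the last arrow is also bijective.
\end{proof}

\begin{prop}\label{prop:quotient}
\begin{enumerate}
\item Let $\pi$ be an irreducible representation of $G$ such that $\sigma=\Ord_{\lambda_0}(\pi)\ne0$.
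Then $\sigma$ is irreducible and $\pi$ is a quotient of $\Ind_P^G\sigma$.
\item Let $\sigma$ be an irreducible representation of $M$ on which $t_{\lambda_0}$ is locally finite.
Then $\Ind_P^G\sigma$ has at most one maximal proper subrepresentation.
If $\pi$ is an irreducible quotient, then $\Ord_{\lambda_0}(\pi)\simeq\sigma$ and $\End_G(\pi)\simeq\End_M(\sigma)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\sigma'\subset\sigma$ be a nonzero subrepresentation.
Lemma~\ref{lem:adjunction} gives a nonzero, hence surjective, map $\Ind_P^G\sigma'\to\pi$.
The corresponding map of Lemma~\ref{lem:Ord of quotient} is the inclusion $\sigma'\subset\sigma$.
So $\sigma'=\sigma$.

(2) By Lemma~\ref{lem:Ord of quotient}, every nonzero quotient of $I$ has ordinary part $\sigma$.
If $A\ne A'$ were maximal, then $I/A\oplus I/A'$ would be a quotient with ordinary part $\sigma\oplus\sigma$.
This is impossible.
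The functor $\Ord_{\lambda_0}$ gives a homomorphism of division algebras $\End_G(\pi)\to\End_M(\sigma)$.
An automorphism of $\sigma$ acts on $I$ and preserves its unique maximal subrepresentation.
So it comes from an automorphism of $\pi$.
\end{proof}

\section{A theorem on the highest cell}\label{sec:key}
\subsection{Cells with a larger symmetry}
For $\lambda\in X_*$, let $Q=LR$ be the standard parabolic subgroup with Levi subgroup $L$ and unipotent radical $R$ such that
\begin{equation}\label{eq:Q}
\Pi_L=\{\alpha\in\Pi\mid\langle\alpha,\lambda\rangle\le0\},\qquad\text{and put}\quad\nu=\sum_{v\in W_L}v\lambda.
\end{equation}

\begin{thm}\label{thm:key}
Assume that $\tau\ne0$ and that the action of $B$ on $X=X_\lambda(\tau)$ extends to a representation of $Q$.
Then the following hold.
\begin{enumerate}
\item $R\subset P_\lambda$ and $P_\nu=Q$.
\item $\Ord_\nu(X)\ne0$.
\item $\Ord_{N_\nu\cap M_\lambda,\nu}(\tau)\ne0$.
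\end{enumerate}
\end{thm}
\begin{proof}
Consider the set
\[
\mathcal{E}=\{\mu\in X_*\mid\Ord_{R\cap N_\mu,\mu}(X)\ne0\}.
\]
The group $L$ acts on $X$ and normalizes $R$.
So $\mathcal{E}$ is $W_L$-stable by~\eqref{eq:conjugation}.
The positive roots of $L$ are nonpositive on $\lambda$.
Hence $U^\lambda=R\cap N_\lambda$, and $\lambda\in\mathcal{E}$ by~\eqref{eq:iota}.

Let $w_L$ be the longest element of $W_L$.
We show that $w_L\lambda$ is dominant.
It is nonnegative on $\Pi_L$.
Let $\alpha\in\Pi\setminus\Pi_L$.
Then $w_L\alpha$ is a root of $R\cap N_{w_L\lambda}$.
Since $w_L\lambda\in\mathcal{E}$, Lemma~\ref{lem:down}~(1) gives $\langle\alpha,w_L\lambda\rangle=\langle w_L\alpha,\lambda\rangle\ge0$.
So $w_L\lambda$ is dominant, and $R\subset P_{w_L\lambda}$.
By conjugation, $R\subset P_{v\lambda}$ for all $v\in W_L$.
Therefore $\langle\alpha,\nu\rangle\ge\langle\alpha,\lambda\rangle>0$ for $\alpha\in\Pi\setminus\Pi_L$.
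As $\nu$ is $W_L$-invariant, it vanishes on $\Pi_L$.
This proves (1).

Put $\mathcal{E}^+=\{\mu\in\mathcal{E}\mid R\subset P_\mu\}$.
This set is $W_L$-stable and contains $\lambda$.
Let $\mu\in\mathcal{E}^+$.
By Lemma~\ref{lem:down}~(2), we have $\Ord_{R\cap N_\mu\cap M_\lambda,\mu}(\tau)\ne0$.
By Lemma~\ref{lem:up}, it follows that $\mu+\lambda\in\mathcal{E}^+$.
Since $\mu+v\lambda=v(v^{-1}\mu+\lambda)$, the set $\mathcal{E}^+$ is stable under addition of $v\lambda$ for every $v\in W_L$.
Hence $\nu\in\mathcal{E}^+$.
As $N_\nu=R$, this is (2).
Applying Lemma~\ref{lem:down}~(2) once more, we get (3).
\end{proof}

\subsection{Subquotients of a parabolic induction}
We return to the notation of~\ref{subsec:Bruhat}.
Let $\pi=A/A'$ be a nonzero subquotient of $I=\Ind_P^G\sigma$.
Let $w$ be a maximal element of $W(\pi)$ for the Bruhat order, and choose $\preceq$ so that $\Omega_{\succeq w}=\Omega_w$.
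Put $\lambda=w\lambda_0$, and define $Q=LR$ and $\nu$ by~\eqref{eq:Q}.

\begin{lem}\label{lem:top}
The space $\pi(\Omega_w)$ is a $Q$-subrepresentation of $\pi$, and it is equal to $\gr_w\pi$.
Hence Theorem~\ref{thm:key} applies to it.
\end{lem}
\begin{proof}
By the maximality of $w$, we have $\pi(\Omega_{\succ w})=0$.
Let $\alpha\in\Pi_L$, so that $\langle w^{-1}\alpha,\lambda_0\rangle\le0$.
If $w^{-1}\alpha$ were negative, it would be a negative root of $M$, because $\lambda_0$ is anti-dominant.
But $w$ sends such roots to negative roots.
Hence $w^{-1}\alpha>0$, and $Q\Omega_w=\Omega_w$ by~\eqref{eq:stable}.
\end{proof}

\begin{prop}\label{prop:not cuspidal}
If $P\ne G$, then no nonzero subquotient $\pi$ of $I$ is cuspidal.
\end{prop}
\begin{proof}
If $Q\ne G$, then $N_\nu\ne1$ and $\Ord_\nu(\pi)\ne0$ by Theorem~\ref{thm:key}.
If $Q=G$, then $\lambda$ is anti-dominant.
So $w=1$, $\Omega_w=G$ and $\pi\simeq X_{\lambda_0}(\tau)$ for some $\tau$.
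Since $B_{\lambda_0}=B$, the group $N$ acts trivially on $\pi$.
Hence $\Sigma(\pi)\ne\emptyset$.
\end{proof}

The following proposition plays the role of the change of weight theorem.

\begin{prop}\label{prop:extends}
Assume that $\sigma$ is quasi-simple and right cuspidal, and that $r_w(A'\cap I(\Omega_w))=0$.
Then there is a standard Levi subgroup $M'\supset M$ with the following properties.
\begin{enumerate}
\item $\sigma$ extends to a representation of $M'$ which is trivial on $M'\cap N$.
\item $w\alpha>0$ for all $\alpha\in\Pi_{M'}$.
\item If $M'=M$, then $A=I$.
\end{enumerate}
\end{prop}
\begin{proof}
By the assumption on $A'$, the map $r_w$ identifies $Y=\pi(\Omega_w)$ with $X_\lambda(\tau)$ for a nonzero \emph{subspace} $\tau\subset{}^w\sigma$.
By Theorem~\ref{thm:key}~(3), we have $\Ord_{N_\nu\cap M_\lambda,\nu}({}^w\sigma)\ne0$.
Since $\sigma$ is right cuspidal, $N_\nu\cap M_\lambda=1$.
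Hence $M_\lambda\subset L$.
Together with $R\subset P_\lambda$, this gives $R\subset N_\lambda$.
Therefore
\[
U^\lambda=R,\qquad B_\lambda=B\cap L,\qquad P_{-\lambda}\subset P_{-\nu}.
\]
So $\dot w^{-1}P_{-\nu}\dot w$ is a standard parabolic subgroup containing $P$.
Let $M'=\dot w^{-1}L\dot w$ be its Levi subgroup.

For $g\in L\cap P_{-\lambda}$, $f\in I(\Omega_w)$ and $u\in R$, we have
\begin{equation}\label{eq:Levi action}
(gf)(u\dot w)={}^w\sigma(g)f(g^{-1}ug\dot w).
\end{equation}
The space $Y\simeq C_c^\infty(R,\tau)$ is stable under $M_\lambda\subset Q$.
So $\tau$ is $M_\lambda$-stable, and $\tau={}^w\sigma$ by irreducibility.
The element $t_\nu$ is central in $M_\lambda$, hence locally finite on ${}^w\sigma$.
Thus we may also write $Y=X_\nu({}^w\sigma|_{B\cap L})$.
By Lemma~\ref{lem:down}~(3), the map $\iota\colon{}^w\sigma\to\Ord_\nu(Y)$ is bijective.
By~\eqref{eq:Levi action}, it is $(L\cap P_{-\lambda})$-equivariant.
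But $\Ord_\nu(Y)$ is a smooth representation of $L$ by Lemma~\ref{lem:smooth}.
Conjugating by $\dot w^{-1}$, we get (1).

If $\alpha\in\Pi_{M'}\setminus\Pi_M$, then $w\alpha$ is a root of $L$ with $\langle w\alpha,\lambda\rangle<0$.
The negative roots of $L$ are nonnegative on $\lambda$, so $w\alpha>0$.
Since $w\in W(M)$, this gives (2).

If $M'=M$, then $L=M_\lambda$ and $\lambda$ is dominant.
So $w=w_1$, and $r_w$ is injective on $I(\Omega_w)$.
Since $\tau={}^w\sigma$, we get $A\supset I(\Omega_w)$.
Hence $A=I$.
\end{proof}

\section{Classification Theorem}\label{sec:class}
\subsection{Construction of representations}
In this section, $\mathcal{P}$ denotes the set of triples $\Lambda=(\Pi_1,\Pi_2,\sigma_1)$ in which $\sigma_1$ is a quasi-simple \emph{cuspidal} representation of $M_{\Pi_1}$ (Definition~\ref{defn:cuspidal}), taken up to isomorphism, and $\Pi_2\subset\Pi_{\sigma_1}$.
Corollary~\ref{cor:supercuspidal}, applied to the Levi subgroups, will show that this is the set defined in the introduction.

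Fix $\Lambda\in\mathcal{P}$.
We extend $\sigma_1$ to $M_\Lambda$ by Lemma~\ref{lem:extension}, inflate it to $P_\Lambda$, and define $I(\Lambda)$ as in the introduction.
For $\Theta\subset\Pi_{\sigma_1}$, the group $N_{\Pi_1\cup\Theta}\subset G_{\Pi_{\sigma_1}}N_\Lambda$ acts trivially on $\sigma_1$.
Put $I_\Theta=\Ind_{P_{\Pi_1\cup\Theta}}^G\sigma_1$.
Then $I_{\Theta'}\subset I_\Theta$ for $\Theta'\supset\Theta$.
We have $I_\Theta\simeq\Ind_{P_\Lambda}^G(\sigma_1\otimes\Ind_{P_{\Pi_1\cup\Theta}}^{P_\Lambda}\trivrep)$, compatibly with these inclusions.
By the exactness of induction,
\begin{equation}\label{eq:presentation}
I(\Lambda)\simeq I_{\Pi_2}/A_\Lambda,\qquad A_\Lambda=\sum_{\Pi_2\subsetneq\Theta\subset\Pi_{\sigma_1}}I_\Theta.
\end{equation}

We apply~\ref{subsec:Bruhat} to $P=MN=P_{\Pi_1\cup\Pi_2}$ and $\rho=\sigma_1|_M$, so that $I=I_{\Pi_2}$.
By Lemmas~\ref{lem:extension} and~\ref{lem:cuspidal extension}, $\rho$ is quasi-simple and right cuspidal.
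Since $\sigma_1$ is cuspidal, $\Sigma(\rho)=\Pi_2$.
In particular, the pair $(P,\rho)$ determines $\Lambda$.
For $w\in W(M)$, put
\[
D(w)=\{\alpha\in\Pi_{\sigma_1}\mid w\alpha>0\}\supset\Pi_2.
\]
For special representations, descriptions like the following one are in~\cite{GK,Ly}.

\begin{lem}\label{lem:graded pieces}
Fix an order $\preceq$ on $W(M)$.
\begin{enumerate}
\item The space $r_w(A_\Lambda\cap I(\Omega_{\succeq w}))$ is zero if $D(w)=\Pi_2$, and it is $X_{w\lambda_0}({}^w\rho)$ otherwise.
\item The representation $I_{\Pi_2}$ has a filtration whose graded pieces are the $I(\Pi_1,\Theta,\sigma_1)$ for $\Pi_2\subset\Theta\subset\Pi_{\sigma_1}$, each taken once.
\end{enumerate}
\end{lem}
\begin{proof}
Let $w\in W(M)$ and $P'=M'N'=P_{\Pi_1\cup D(w)}$.
Then $w\in W(M')$.
The roots of $P'$ which are not roots of $P$ are negative roots of $M'$, and $w$ keeps them negative.
Hence $B\cap\dot wP'\dot w^{-1}=B\cap\dot wP\dot w^{-1}$.
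By~\eqref{eq:Bruhat} for $P'$, the map $r_w\colon I_{D(w)}\cap I(\Omega_w)\to X_{w\lambda_0}({}^w\rho)$ is surjective.
Choose a subspace $E_w$ of its source on which it is bijective.
Then $I(\Omega_{\succeq w})=\bigoplus_{v\succeq w}E_v$.
We claim that
\begin{equation}\label{eq:decomposition}
I_\Theta=\bigoplus_{D(w)\supset\Theta}E_w\qquad(\Pi_2\subset\Theta\subset\Pi_{\sigma_1}).
\end{equation}
The right side is contained in the left side.
If they differ, there is a nonzero $f\in I_\Theta$ whose components all have $D(w)\not\supset\Theta$.
Let $w$ be the $\preceq$-smallest index of a nonzero component.
Then $f\in I(\Omega_{\succeq w})$, and $f(b\dot w)\ne0$ for some $b\in B$.
Take $\alpha\in\Theta$ with $w\alpha<0$.
Since $f\in I_\Theta$, we have $f(b\dot wn_\alpha)\ne0$.
But $b\dot wn_\alpha\in B\dot vP$ for some $v\in W(M)$ with $v\le ws_\alpha<w$.
This is a contradiction, and~\eqref{eq:decomposition} follows.

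Therefore $A_\Lambda=\bigoplus_{D(w)\ne\Pi_2}E_w$, which gives (1).
For (2), list the sets $\Theta$ as $\Theta_1,\Theta_2,\dots$ with nonincreasing cardinality.
By~\eqref{eq:decomposition}, we have $I_{\Theta_i}\cap\sum_{j<i}I_{\Theta_j}=\sum_{\Theta\supsetneq\Theta_i}I_\Theta$.
So the spaces $\sum_{j\le i}I_{\Theta_j}$ form the required filtration.
\end{proof}

\subsection{Irreducibility of the representation}
\begin{prop}\label{prop:irreducible}
The representation $I(\Lambda)$ is quasi-simple, and $\End_G(I(\Lambda))\simeq\End_{M_{\Pi_1}}(\sigma_1)$.
\end{prop}
\begin{proof}
The element $w_1$ sends the roots in $\Pi\setminus\Pi_M$ to negative roots.
So $D(w_1)=\Pi_2$, and $I(\Lambda)\ne0$ by Lemma~\ref{lem:graded pieces}.

Let $A\subset I$ be a subrepresentation with $A\supsetneq A_\Lambda$.
Take a maximal element $w$ of $W(A/A_\Lambda)$, and an order with $\Omega_{\succeq w}=\Omega_w$.
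Since $\gr_w(A/A_\Lambda)\ne0$, Lemma~\ref{lem:graded pieces} shows that $D(w)=\Pi_2$ and $r_w(A_\Lambda\cap I(\Omega_w))=0$.
Let $M'$ be given by Proposition~\ref{prop:extends}, and let $\rho'$ be the extension of $\rho$ to $M'$.

Suppose that there is $\alpha\in\Pi_{M'}\setminus\Pi_M$.
Then $\alpha\in\Sigma(\rho')$.
Since $\sigma_1$ is cuspidal, $\Pi_1\cap\Sigma(\rho')=\emptyset$.
By Lemma~\ref{lem:trivial roots}, $\alpha$ is orthogonal to $\Pi_1$ and $Z_\alpha$ acts trivially on $\sigma_1$.
Thus $\alpha\in\Pi_{\sigma_1}$.
We also have $w\alpha>0$.
So $\alpha\in D(w)=\Pi_2$, a contradiction.
Hence $M'=M$ and $A=I$.
This proves that $I(\Lambda)$ is irreducible.

By Proposition~\ref{prop:quotient}~(2) and Lemma~\ref{lem:extension}, we have $\End_G(I(\Lambda))\simeq\End_M(\rho)=\End_{M_{\Pi_1}}(\sigma_1)$.
So $I(\Lambda)$ is quasi-simple.
\end{proof}

\subsection{Classification theorem}
\begin{thm}\label{thm:main}
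Every quasi-simple representation of $G$ is isomorphic to $I(\Lambda)$ for exactly one $\Lambda\in\mathcal{P}$.
\end{thm}
\begin{proof}
We begin with existence.
Let $\pi$ be quasi-simple.
Take a standard parabolic subgroup $P=MN$ which is minimal such that $\pi$ is a quotient of $\Ind_P^G\rho$ for some quasi-simple $\rho$.
The group $G$ has this property, so $P$ exists.

We claim that $\rho$ is right cuspidal.
If not, $\Ord_{M\cap N_\mu,\mu}(\rho)\ne0$ for some $\mu$ with $M\cap N_\mu\ne1$.
By~\eqref{eq:conjugation}, we may assume that $\mu$ is anti-dominant for $M$.
By Proposition~\ref{prop:quotient} for the group $M$, the representation $\rho$ is a quotient of $\Ind_{M\cap P_{-\mu}}^M\rho'$, where $\rho'$ is irreducible and has the same endomorphism ring as $\rho$.
Induction is exact and transitive, so this contradicts the minimality of $P$.

Put $\Pi_2=\Sigma(\rho)$, $\Pi_1=\Pi_M\setminus\Pi_2$ and $\sigma_1=\rho|_{M_{\Pi_1}}$.
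By Lemma~\ref{lem:trivial roots}, $\Pi_1\perp\Pi_2$ and $G_{\Pi_2}$ acts trivially on $\rho$.
By Lemmas~\ref{lem:extension} and~\ref{lem:cuspidal extension}, $\sigma_1$ is quasi-simple and cuspidal, and $\Pi_2\subset\Pi_{\sigma_1}$.
So $\Lambda=(\Pi_1,\Pi_2,\sigma_1)\in\mathcal{P}$ and $\Ind_P^G\rho=I_{\Pi_2}$.
Both $\pi$ and $I(\Lambda)$ are irreducible quotients of this representation.
By Proposition~\ref{prop:quotient}~(2), $\pi\simeq I(\Lambda)$.

Now we prove uniqueness.
Assume that $\pi\simeq I(\Lambda)\simeq I(\Lambda')$.
Let $(P,\rho,\lambda_0)$ and $(P',\rho',\lambda_0')$ be the data attached to $\Lambda$ and $\Lambda'$.
Let $\mu$ be the dominant element of $W\lambda_0'$.
By Proposition~\ref{prop:quotient}~(2) and~\eqref{eq:conjugation}, we have $\Ord_\mu(\pi)\ne0$.
By Lemma~\ref{lem:graded pieces}, each $\gr_wI(\Lambda)$ is zero or $X_{w\lambda_0}({}^w\rho)$.
So $\Ord_\mu(X_\lambda({}^w\rho))\ne0$ for some $w$, where $\lambda=w\lambda_0$.
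We apply Lemma~\ref{lem:down} with $R=U$.
Part (1) gives $N_\mu\cap N_{-\lambda}=1$.
Since $\rho$ is right cuspidal, part (2) gives $N_\mu\cap M_\lambda=1$.
Hence $N_\mu\subset N_\lambda$, that is, $P_{-\lambda}\subset P_{-\mu}$.
So $P$ is contained in a conjugate of $P'$.
This conjugate is standard, hence equal to $P'$.
By symmetry $P=P'$, and we may take $\lambda_0=\lambda_0'$.
Then $\rho\simeq\Ord_{\lambda_0}(\pi)\simeq\rho'$.
Therefore $\Lambda=\Lambda'$.
\end{proof}

\subsection{Corollaries and the admissible case}
\begin{cor}\label{cor:supercuspidal}
For a quasi-simple representation $\pi$ of $G$, the following are equivalent.
\begin{enumerate}
\item $\pi$ is supercuspidal.
\item $\pi$ is cuspidal.
\item $\pi$ is not a subquotient of $\Ind_P^G\sigma$ for any proper parabolic subgroup $P=MN$ and any $\sigma$ on which each element of the center of $M$ is locally finite.
\end{enumerate}
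\end{cor}
\begin{proof}
By conjugation, it is enough to consider standard $P$.
Proposition~\ref{prop:not cuspidal} shows that (2) implies (3).
Clearly (3) implies (1).
Write $\pi=I(\Pi_1,\Pi_2,\sigma_1)$.
It is a subquotient of $\Ind_{P_{\Pi_1}}^G\sigma_1$.
If (1) holds, then $\Pi_1=\Pi$ and $\pi=\sigma_1$ is cuspidal.
\end{proof}

\begin{cor}\label{cor:length}
Let $P=MN$ be a standard parabolic subgroup and $\sigma$ the quasi-simple representation of $M$ with parameter $(\Pi_1,\Pi_2,\sigma_1)$.
Then $\Ind_P^G\sigma$ has finite length.
Its composition factors are the $I(\Pi_1,\Theta,\sigma_1)$ with $\Theta\subset\Pi_{\sigma_1}$ and $\Theta\cap\Pi_M=\Pi_2$, each with multiplicity one.
\end{cor}
\begin{proof}
By~\eqref{eq:presentation} for $M$, the representation $\Ind_P^G\sigma$ is the quotient of $I_{\Pi_2}$ by the sum of the $I_{\Theta'}$ with $\Pi_2\subsetneq\Theta'\subset\Pi_{\sigma_1}\cap\Pi_M$.
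By Lemma~\ref{lem:graded pieces}~(2), Proposition~\ref{prop:irreducible} and Theorem~\ref{thm:main}, every $I_{\Theta'}$ is multiplicity free, with composition factors $I(\Pi_1,\Theta,\sigma_1)$ for $\Theta\supset\Theta'$.
The corollary follows.
\end{proof}

\begin{rem}\label{rem:principal series}
An irreducible representation $\xi$ of $Z$ is finite-dimensional.
Indeed, $Z$ is compact modulo its central subgroup $\{t_\lambda\}$.
So $\xi$ is a finitely generated $C[X_*]$-module, and being irreducible it is killed by a maximal ideal.
Hence $\Ind_B^G\xi$ has length $2^c$, where $c$ is the number of $\alpha\in\Pi$ such that $\xi$ is trivial on $Z_\alpha$.
Also, in Corollary~\ref{cor:length}, $\Ind_P^G\sigma$ is irreducible if $\Gamma\cap G_\alpha$ acts nontrivially on $\sigma$ for each $\alpha\in\Pi\setminus\Pi_M$.
These statements generalize the results of~\cite{KP} on principal series and on induction from the Siegel parabolic subgroup.
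\end{rem}

\begin{cor}\label{cor:all}
Let $\pi$ be any irreducible representation of $G$, and let $C'$ be the center of $\End_G(\pi)$.
Then there is a unique parameter $\Lambda$ over the field $C'$ such that $\pi\simeq I(\Lambda)$ over $C'$.
\end{cor}
\begin{proof}
As a representation over $C'$, $\pi$ is irreducible and has the same endomorphism ring.
So it is quasi-simple over $C'$, and Theorem~\ref{thm:main} applies.
\end{proof}

For the next proposition we use two known facts.
Special representations of a connected reductive group over $F$ are admissible~\cite[Th\'eor\`eme~3.1]{Ly}.
The group of $F$-points of a simply connected, almost $F$-simple, isotropic group is generated by its root subgroups; see~\cite[II.3]{AHHV}.

\begin{prop}\label{prop:admissible}
The representation $I(\Lambda)$ is admissible if and only if $\sigma_1$ is admissible.
\end{prop}
\begin{proof}
Assume that $I(\Lambda)$ is admissible.
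By Lemma~\ref{lem:graded pieces} for $w_1$, the space $I^\circ=C_c^\infty(\overline{N},\rho)$ injects into $I(\Lambda)$.
Let $J\subset M$ be a compact open subgroup.
The set $\overline{N}_0JN/N$ is compact and open in $G/N$, so it is stable under an open subgroup $J'$ of $G$.
Then $J'$ fixes $[\overline{N}_0,v]$ for every $v\in\rho^J$.
Hence $\rho$ is admissible, and so is $\sigma_1$ by Lemma~\ref{lem:extension}.

Conversely, assume that $\sigma_1$ is admissible.
Put $\Sigma=\Pi_{\sigma_1}$, and let $J\subset M_\Lambda$ be a compact open subgroup.
In the simply connected cover of the derived group of the algebraic group underlying $M_\Lambda$, let $\mathbf{H}$ be the product of the isotropic almost $F$-simple factors corresponding to $\Sigma$.
The groups $\mathbf{H}(F)$ and $G_\Sigma$ have the same image in $\mathbf{G}(F)$.
The representation $\Sp_\Lambda$ is trivial on $\Gamma$.
Its pull-back to $\mathbf{H}(F)$ is the special representation attached to $\Pi_2$, because the flag varieties which define them coincide.
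Choose an open pro-$p$ subgroup $J_H\subset\mathbf{H}(F)$ whose image in $\mathbf{G}(F)$ lies in that of $J$.
The image of $h\in J_H$ has a lift in $J$ and a lift in $G_\Sigma$, and their $\#\Gamma$-th powers agree.
Every element of $J_H$ is a $\#\Gamma$-th power.
So the image of $J_H$ lies in that of $J\cap G_\Sigma$, and $E=\Sp_\Lambda^{J\cap G_\Sigma}$ is finite-dimensional.
Let $J'\subset J$ be an open subgroup acting trivially on $E$.
Since $G_\Sigma$ acts trivially on $\sigma_1$, we have $(\sigma_1\otimes\Sp_\Lambda)^J\subset\sigma_1^{J'}\otimes E$.
Thus $\sigma_1\otimes\Sp_\Lambda$ is admissible, and so is its parabolic induction.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}.
It also shows that, for an admissible representation, our notion of supercuspidality agrees with the usual one, in which only admissible inducing representations are allowed.

\subsection{Supersingular representations}
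In this subsection, $\Gamma=1$ and $C$ is algebraically closed.
We recall some results from~\cite{HV12} and~\cite[I.5, I.6, Chapter~III]{AHHV}.
Let $K$ be the parahoric subgroup of a special point in the apartment of our torus.
Then $G=KB$.
Let $V$ now denote an irreducible representation of $K$.
The algebra $\mathcal{H}_G(V)=\End_G(\cInd_K^GV)$ is a convolution algebra of functions $G\to\End(V)$, and it acts on $\Hom_K(V,\pi)$.
Let $\mathcal{Z}_G(V)$ be its center.
A \emph{Hecke eigenvalue} of $\pi$ is a character $\chi\colon\mathcal{Z}_G(V)\to C$ having an eigenvector in $\Hom_K(V,\pi)$, for some $V$.

For a standard parabolic subgroup $P=MN$, the Satake transform $S_M\colon\mathcal{H}_G(V)\to\mathcal{H}_M(V_{N\cap K})$ is an injective homomorphism.
The value $S_M(\varphi)(m)$ is induced by a sum of values of $\varphi$ on the coset $mN$.
The character $\chi$ is \emph{supersingular} if it does not extend to $\mathcal{Z}_M(V_{N\cap K})$ for any $M\ne G$.
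We use the following facts.
\begin{itemize}
\item[(a)] Let $\mu$ be anti-dominant with $M_\mu=M$.
There is $\varphi_\mu\in\mathcal{Z}_G(V)$ such that $S_M(\varphi_\mu)$ is the operator given by the central element $t_\mu$.
A character $\chi$ extends to $\mathcal{Z}_M(V_{N\cap K})$ if and only if $\chi(\varphi_\mu)\ne0$.
For every representation $\sigma$ of $M$, the algebra $\mathcal{H}_G(V)$ acts on $\Hom_K(V,\Ind_P^G\sigma)\simeq\Hom_{M\cap K}(V_{N\cap K},\sigma)$ through $S_M$.
\item[(b)] Let $M$ be the smallest standard Levi subgroup to which $\chi$ extends.
Then $\chi\otimes\cInd_K^GV$ has a finite filtration whose graded pieces are subquotients of $\Ind_P^G(\chi\otimes\cInd_{M\cap K}^MV_{N\cap K})$ \cite[Theorem~6 and the paragraph after it]{AHHV}.
\item[(c)] Let $\xi$ be a finite-dimensional irreducible representation of $Z$.
Every Hecke eigenvalue of a composition factor of $\Ind_B^G\xi$ extends to $\mathcal{Z}_Z(V_{U\cap K})$, hence to $\mathcal{Z}_M(V_{N\cap K})$ for all $M$.
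This is part of the computation of the eigenvalues of $I(P,\sigma,Q)$ in~\cite[Chapter~III]{AHHV}.
\end{itemize}

\begin{thm}\label{thm:Hecke}
Let $\pi$ be an irreducible representation of $G$, $\Lambda=(\Pi_1,\Pi_2,\sigma_1)$ its parameter given by Corollary~\ref{cor:all}, and $\chi$ a Hecke eigenvalue of $\pi$.
Then $\chi$ is supersingular if and only if $\Pi_1=\Pi$.
\end{thm}
\begin{proof}
Assume that $\chi$ is not supersingular.
The representation $\pi$ is a quotient of $\chi\otimes\cInd_K^GV$.
By (b), it is a subquotient of $\Ind_P^G\sigma$, where $P\ne G$ and $\sigma$ has a central character.
By Proposition~\ref{prop:not cuspidal}, $\pi$ is not cuspidal over $C$.
A vector which is $t$-finite over $C$ is $t$-finite over $C'$.
So $\pi$ is not cuspidal over $C'$ either, and $\Pi_1\ne\Pi$.

Conversely, assume that $\Pi_1\ne\Pi$.
From now on we regard $\sigma_1$ as a representation over $C$.
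As special representations are defined over $\mathbb{F}_p$, we have $\pi=\Ind_{P_\Lambda}^G(\sigma_1\otimes_C\Sp_\Lambda)$.
If $P_\Lambda\ne G$, take an anti-dominant $\mu$ with $M_\mu=M_\Lambda$.
By (a), $\varphi_\mu$ is bijective on $\Hom_K(V,\pi)$, so $\chi$ is not supersingular.

It remains to treat the case $P_\Lambda=G$.
Then $\Sigma=\Pi\setminus\Pi_1$ is orthogonal to $\Pi_1$, the group $G_\Sigma$ is normal in $G$, and $\pi=\sigma_1\otimes\Sp_\Lambda$.
Put $\mu=\mu_0-w_\Sigma\mu_0$, where $\mu_0$ is strictly anti-dominant and $w_\Sigma$ is the longest element of $W_\Sigma$.
Then $\mu$ is anti-dominant, $M_\mu=M_{\Pi_1}$, and $t_\mu\in G_\Sigma$.
By (a), it is enough to show that $\varphi_\mu$ is injective on $\Hom_K(V,\pi)$.

The open subgroup $H=G_\Sigma K$ contains $N_{\Pi_1}$ and $t_\mu$.
Hence the restriction of $\varphi_\mu$ to $H$, extended by zero, has the same Satake transform as $\varphi_\mu$.
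So $\varphi_\mu$ is supported in $H$.
It therefore acts on $\Hom_K(V,Y)$ for every representation $Y$ of $H$, functorially in $Y$.
Call $Y$ \emph{good} if this action is injective.
Subrepresentations, extensions and directed unions of good representations are good.
Since $G_\Sigma$ acts trivially on $\sigma_1$, the restriction $\sigma_1|_H$ is a union of finite-dimensional representations.
So it suffices to prove that $\eta\otimes\Sp_\Lambda$ is good for every finite-dimensional irreducible representation $\eta$ of $H/G_\Sigma$.

The group $H\cap N_\Sigma$ acts on $\eta$ through a finite $p$-group.
So the space of coinvariants $\eta_{H\cap N_\Sigma}$ is nonzero.
It is a representation of the image of $H\cap P_\Sigma$ in $P_\Sigma/G_\Sigma N_\Sigma\simeq Z/(Z\cap G_\Sigma)$, which is an open subgroup.
Its compact induction to $Z/(Z\cap G_\Sigma)$ is finitely generated, so it has an irreducible quotient $\xi$.
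By Remark~\ref{rem:principal series}, $\xi$ is finite-dimensional.
We have $\Hom_{H\cap P_\Sigma}(\eta,\xi)\ne0$ and $G=HP_\Sigma$.
By Frobenius reciprocity, $\eta$ embeds into $(\Ind_{P_\Sigma}^G\xi)|_H$.
Hence $\eta\otimes\Sp_\Lambda$ embeds into
\[
(\Ind_{P_\Sigma}^G\xi)\otimes\Sp_\Lambda\simeq\Ind_{P_\Sigma}^G(\xi\otimes\Sp_\Lambda|_{P_\Sigma}).
\]
Since $G/P_{\Pi_1}\simeq P_\Sigma/B$, the restriction $\Sp_\Lambda|_{P_\Sigma}$ is a subquotient of $\Ind_B^{P_\Sigma}\trivrep$.
So the displayed representation is a subquotient of $\Ind_B^G\xi$.
It has finite length, and its composition factors are admissible.
If $\varphi_\mu$ had a nonzero kernel for one of them, this finite-dimensional kernel would contain an eigenvector of $\mathcal{Z}_G(V)$.
This is excluded by (a) and (c).
So all the composition factors are good, and the theorem is proved.
\end{proof}

\end{document}
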